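\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1. }}{\ $\square$\bigskip}
\newcommand{\tho}{\text{\th}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title{The Isenberg--Moncrief conjecture with positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact Cauchy horizon of a smooth four-dimensional vacuum spacetime with positive cosmological constant is generated by a Killing field of the globally hyperbolic region. We do not assume analyticity, non-degeneracy or any condition on the generators. In higher dimensions we obtain the same conclusion unless the horizon is degenerate and a constant attached to it vanishes.
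\end{abstract}

\textbf{keywords} Cauchy horizon, degenerate horizon, Killing field, unique continuation, Teukolsky equation.\\

\textbf{msc2020} 53C50, 83C05, 83C75.

\section{Introduction}

A Cauchy horizon bounds the region of a spacetime which is determined by initial data. Strong cosmic censorship predicts that such horizons are exceptional. For compact horizons, Moncrief and Isenberg proposed a precise reason: the Einstein equations should force the generators to be orbits of a Killing field, \cite{MI83}. They proved this for analytic four-dimensional spacetimes with closed generators. For non-degenerate horizons, that is, those with incomplete generators, the hypotheses were weakened in \cite{FRW,MI20}. The smooth, Ricci-flat, non-degenerate case was finally settled by combining the work of Petersen and R\'acz, \cite{P,PR}, with the constancy of the surface gravity, \cite{RB,GM}.

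Much less is known about degenerate horizons. Hounnonkpe and Minguzzi showed that they carry a geodesic null vector field, \cite{HM}, but the existence of a Killing field has remained open. Without cosmological constant these horizons were conjectured not to exist, \cite{MI20}. With a positive one they do exist (Example \ref{ex}), and they present two difficulties. First, the flow of the geodesic field need not preserve any Riemannian metric on the horizon. The corresponding problem for stationary black holes was treated in \cite{HI} under a Diophantine condition. Second, the uniqueness theorem for wave equations in \cite{P} requires non-zero surface gravity. There are uniqueness results near degenerate horizons, \cite{KL} in the analytic case and \cite{Z} in the smooth one, but they take the Killing field as a hypothesis.

In this paper we prove the conjecture for smooth four-dimensional spacetimes with $\Ric=\lambda g$ and $\lambda>0$, with no further hypothesis on the horizon, Theorem \ref{main}. As in \cite{PR}, the Killing field is constructed on the globally hyperbolic side and it is smooth up to the horizon. We do not consider $\lambda\le0$.

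In Section \ref{s3} we overcome the first difficulty, showing that a suitable generator is Killing for a Riemannian metric on the horizon. In Section \ref{s4} we solve the Killing equation to infinite order and, using the work of Dunajski and Lucietti \cite{DL}, we attach a constant $A\ge0$ to each degenerate horizon. Section \ref{s5} contains an energy estimate which covers, in any dimension, the non-degenerate horizons and those with $A>0$.

This estimate fails when $A=0$, which happens in the Kerr--de Sitter metric with three coincident horizons. Section \ref{s6} treats this case in dimension four. We combine an estimate for the Teukolsky equation, which loses derivatives, with the fact that the error terms are quadratic. The outcome is a classification: near the horizon the metric belongs to an explicit family, Theorem \ref{cold}. The main theorem is deduced in Section \ref{s7}. The case $A=0$ in dimension greater than four is left open.

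\section{Geometry of compact horizons}

Throughout, $(M,g)$ is a smooth time-oriented Lorentzian manifold with $\dim M\ge3$ and $\Ric=\lambda g$, $\lambda>0$. Let $\Sigma$ be a connected, closed, acausal hypersurface without edge. Its domain of dependence $D$ is open and globally hyperbolic. We suppose that the past Cauchy horizon of $\Sigma$ is compact and non-empty, and we call any of its components $H$ a \emph{compact Cauchy horizon}. Future horizons are obtained by reversing time.

By \cite{La,Mi}, $H$ is a smooth totally geodesic null hypersurface. The points close to $H$ on its future side lie in $D$. Since $D$ is strongly causal,
\begin{equation}\label{causal}
\text{no compact hypersurface of $D$ is timelike or null.}
\end{equation}

The Levi-Civita connection restricts to a connection $\nabla$ on $H$. If $\xi$ is a nowhere vanishing null vector field on $H$, then $\nabla_U\xi=\omega(U)\xi$ for a one-form $\omega$, and $\kappa=\omega(\xi)$ is the \emph{surface gravity}. By \cite{HM}, on a compact connected totally geodesic null hypersurface of a spacetime with the null energy condition, $\xi$ can be chosen with $\kappa$ constant. We do so, and we call $H$ \emph{degenerate} if $\kappa=0$. From $R(U,V)\xi=d\omega(U,V)\xi$ we get $d\omega(\xi,U)=\Ric(\xi,U)=0$, hence $L_\xi\omega=0$.

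A covariant tensor on $H$ is \emph{horizontal} if it vanishes whenever an argument is $\xi$, and \emph{basic} if it is also invariant under the flow $\varphi_t$ of $\xi$. The induced metric $\gamma$ is basic, so it defines a Riemannian metric on the local spaces of generators. On basic tensors $\nabla$ is the Levi-Civita connection of this metric, and their norms, traces and divergences refer to it. The flow preserves the $\gamma$-norm of horizontal tensors.

If $\kappa=0$, then $\omega$ is basic and we have the following identity, compare \cite{ABL}.

\begin{lemma}\label{lie}
If $\kappa=0$, then $L_\xi\nabla=G(\omega)\otimes\xi$, where $G(\omega)$ is the basic tensor
\[
G(\omega)=\sym\nabla\omega+\omega\otimes\omega+\tfrac12(\lambda\gamma-\Ric^\gamma).
\]
\end{lemma}

\begin{proof}
We have $(L_\xi\nabla)(U,V)=\big((\nabla_U\omega)(V)+\omega(U)\omega(V)\big)\xi+R(\xi,U)V$, which is symmetric in $U,V$. By the pair symmetry of the curvature, $R(\xi,U)V$ is orthogonal to $TH$, so it equals $B(U,V)\xi$ for some $B$. Computing the Ricci tensor in a null frame gives $\Ric(U,V)=\Ric^\gamma(U,V)+B(U,V)+B(V,U)$.
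\end{proof}

In terms of $X=-2\omega$, the condition $G(\omega)=0$ is the \emph{near-horizon equation}
\begin{equation}\label{nh}
\Ric^\gamma=\tfrac12X\otimes X-\sym\nabla X+\lambda\gamma.
\end{equation}
A tensor is called \emph{flat} if it vanishes to infinite order on $H$. We write $\Rm*u$ for any linear combination of contractions of the curvature tensor with $u$.

\section{An invariant Riemannian metric on the horizon}\label{s3}

A one-form $\theta$ on $H$ with $\theta(\xi)=1$ gives the Riemannian metric $\widetilde g=\gamma+\theta\otimes\theta$, the rigged metric of \cite{GO}. We want to choose $\xi$ and $\theta$ so that $\xi$ is Killing for it. We begin with a Bochner argument.

\begin{lemma}\label{bochner}
Suppose that a basic one-form $X$ satisfies (\ref{nh}).
\begin{enumerate}
\item A closed basic one-form $\beta$ with $\dv\beta-\langle X,\beta\rangle$ constant is zero.
\item Every closed basic one-form is the differential of a basic function.
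\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal Lf=\dv df-\langle X,df\rangle$. In the first point, the Bochner formula gives
\[
\tfrac12\mathcal L|\beta|^2=|\nabla\beta|^2+(\Ric^\gamma+\sym\nabla X)(\beta,\beta)\ge\lambda|\beta|^2,
\]
and we evaluate at a maximum of $|\beta|$.

On basic functions $\mathcal L$ has the symbol of the basic Laplacian, so it is Fredholm of index zero, \cite{EK}. By the maximum principle its kernel consists of the constants and its range does not contain $1$. Hence, given a closed basic $\beta$, there is a basic $f$ such that the first point applies to $\beta-df$.
\end{proof}

\begin{proposition}\label{iso}
We can choose $\xi$ with $\kappa$ constant and $\theta$ with $\theta(\xi)=1$ so that $L_\xi\theta=0$. If $\kappa=0$, then in addition $X=-2\omega$ satisfies (\ref{nh}).
\end{proposition}

\begin{proof}
If $\kappa\ne0$, take $\theta=\omega/\kappa$. Suppose $\kappa=0$, take any $\theta$ with $\theta(\xi)=1$ and put $\theta_t=\varphi_t^*\theta$. The form $\dot\theta_t=\varphi_t^*(i_\xi d\theta)$ is horizontal, so it is bounded uniformly in $t$. Since $(\nabla_U\theta)(\xi)=-\omega(U)$ and $\nabla_\xi\theta=\dot\theta_0-\omega$, the tensor
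\[
\nabla\theta+\omega\otimes\theta+\theta\otimes\omega-\theta\otimes\dot\theta_0
\]
is horizontal too, and so its pullbacks by the flow are bounded. Lemma \ref{lie} gives $\varphi_t^*(\nabla\theta)=\nabla\theta_t-tG(\omega)$. Therefore
\begin{equation}\label{thetat}
\nabla\theta_t+\omega\otimes\theta_t+\theta_t\otimes\omega-\theta_t\otimes\dot\theta_t=tG(\omega)+O(1).
\end{equation}

In particular the forms $(\theta_t-\theta)/t$, $t\ge1$, are bounded in $C^1$. They are the time averages of $\dot\theta_0$ under a group of isometries of the Banach space of continuous horizontal forms. Being precompact in this space, they converge uniformly to a horizontal form $\nu$, by the mean ergodic theorem. Thus $\theta_t=t\nu+o(t)$ and
\[
\int_0^T\theta_t\otimes\dot\theta_t\,dt=\nu\otimes\int_0^Tt\,\dot\theta_t\,dt+o(T^2)=\tfrac12T^2\nu\otimes\nu+o(T^2).
\]
Integrating (\ref{thetat}), we see that $2T^{-2}\int_0^T\theta_t\,dt$ converges to $\nu$ in $C^1$ and
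\[
\nabla\nu+\omega\otimes\nu+\nu\otimes\omega-\nu\otimes\nu=G(\omega).
\]
Hence $\nu$ is smooth, closed and basic, and $G(\omega-\nu)=0$. By Lemma \ref{bochner}, $\nu=df$ with $f$ basic. Replacing $\xi,\theta$ by $e^{-f}\xi,e^f\theta$ subtracts $df$ from both $\omega$ and $\dot\theta_0$. So we can suppose that $G(\omega)=0$ and $\theta_t=o(t)$.

We claim that $\theta_t$ is now bounded for $t\ge0$. Otherwise, take $t_j$ with $R_j=\|\theta_{t_j}\|_{C^0}\to\infty$ and put
\[
\tau_j=\sqrt{R_j},\qquad \beta_j=\frac1{R_j\tau_j}\int_{t_j}^{t_j+\tau_j}\theta_t\,dt.
\]
Then $\|\beta_j\|_{C^0}\to1$, $\beta_j(\xi)\to0$ and, by (\ref{thetat}),
\[
\nabla\beta_j+\omega\otimes\beta_j+\beta_j\otimes\omega
=\frac{\theta_{t_j}}{R_j}\otimes\varphi_{t_j}^*\Big(\frac{\theta_{\tau_j}-\theta}{\tau_j}\Big)+O\Big(\frac{\tau_j}{R_j}\Big)\longrightarrow0.
\]
A subsequence converges in $C^1$ to a horizontal form $\beta\ne0$ with $\nabla\beta=-\omega\otimes\beta-\beta\otimes\omega$. This form is smooth, closed and basic, and $\dv\beta=\langle X,\beta\rangle$, contradicting Lemma \ref{bochner}.

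Since $\theta_{-t}-\theta=-\varphi_{-t}^*(\theta_t-\theta)$, the bound holds for all $t$. So the differentials $d\varphi_t$ and their inverses are uniformly bounded. By Lemma \ref{lie} the $\varphi_t$ belong to the affine group of $(H,\nabla)$. This is a Lie group whose orbit maps into the frame bundle are closed embeddings, \cite{Ko}. Hence the closure of the flow is a torus, and we average $\theta$ over it.
\end{proof}

\section{The Killing equation at the horizon}\label{s4}

Fix $\xi,\theta$ as in Proposition \ref{iso}. Let $N$ be the null vector field along $H$ with $g(N,\cdot)=\theta$ on $TH$. Changing the signs of $\xi$ and $\theta$, we can suppose that $N$ points into $D$. The map $(r,p)\mapsto\exp_p(rN)$ gives a collar $[0,r_0]\times H$ on which
\[
g=dr\otimes\theta+\theta\otimes dr+g_r,
\]
where the $g_r$ are symmetric tensors on $H$. We extend $\xi$ independently of $r$. On $H$ we have $\nabla r=\xi$, $\nabla^2r|_{TH\times TH}=0$ and $\Box r=2\kappa$. Moreover,
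\begin{equation}\label{first}
g(\nabla r,\nabla r)=2\kappa r+O(r^2),\qquad \partial_rg_r(\xi,\cdot)|_{r=0}=-2\omega.
\end{equation}

The following induction is a coordinate-free form of the one in \cite{MI83}, see also \cite{PR}.

\begin{proposition}\label{formal}
The tensor $h=L_\xi g$ is flat.
\end{proposition}

\begin{proof}
We have $h(\partial_r,\cdot)=0$, $h=O(r)$ and the linearized Einstein equation
\begin{equation}\label{lin}
\Box h+\nabla^2\tr h-2\sym\nabla\dv h+\Rm*h=0.
\end{equation}
Suppose that $h=r^j\alpha$ with $\alpha$ smooth and $j\ge1$. Then $\alpha(\xi,\cdot)=0$ on $H$. For $j=1$ this follows from (\ref{first}) and $L_\xi\omega=0$. For $j\ge2$ it is the coefficient of $r^{j-2}$ in (\ref{lin}), evaluated on $(\partial_r,U)$ with $U\in TH$. Consequently $\dv h=O(r^j)$.

Now evaluate (\ref{lin}) on vectors tangent to the level sets of $r$. All the terms are $O(r^j)$ except for
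\[
\Box h=2jr^{j-1}(\nabla_\xi\alpha+j\kappa\alpha)+O(r^j).
\]
Thus $L_\xi\alpha+j\kappa\alpha=0$ on $TH$. Since the flow is $\widetilde g$-isometric, the pullbacks of any tensor on $H$ are bounded. If $\kappa\neq0$, this gives $\alpha=0$ on $H$. If $\kappa=0$, then $\varphi_t^*\partial_r^jg_r=\partial_r^jg_r+j!\,t\alpha$ at $r=0$, and again $\alpha=0$. Hence $h=O(r^{j+1})$.
\end{proof}

For the rest of this section we suppose $\kappa=0$. The next result is due to \cite{DL,CDKL} for compact cross-sections. Our $H$ need not have one, so we indicate why the proof carries over.

\begin{proposition}\label{dl}
There is a positive basic function $\Gamma$ such that $K=\Gamma X+d\Gamma$ is dual to a Killing field of $\gamma$ which preserves $\Gamma$, and the function
\begin{equation}\label{A}
A=-\frac{|K|^2}{2\Gamma}+\frac12\dv d\Gamma+\lambda\Gamma
\end{equation}
is constant.
\end{proposition}

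\begin{proof}
As $\xi$ is a unit Killing field of $\widetilde g$, the divergence of a basic form is its $\widetilde g$-divergence. On the compact manifold $(H,\widetilde g)$ the equation $\dv(d\Gamma+\Gamma X)=0$ has a positive solution, unique up to scale, \cite[Lemma 2.2]{DL}. By uniqueness it is basic. When $\dv K=0$, the local identity of \cite[Proposition 2.1]{DL} for solutions of (\ref{nh}) reads
\[
|\sym\nabla K|^2=\dv\Big((\sym\nabla K)(K,\cdot)-\big(\tfrac12\dv d\Gamma+\lambda\Gamma\big)K\Big).
\]
Integration over $H$ shows that $K$ is Killing. Differentiating the trace of (\ref{nh}) along $K$, we find that $f=\langle K,d\log\Gamma\rangle$ satisfies $\dv(\Gamma df)=f|K|^2/\Gamma$. Multiplying by $f$ and integrating, $f$ is constant, and it vanishes at a maximum of $\Gamma$. Finally, if $K$ is Killing and preserves $\Gamma$, the contracted Bianchi identity for (\ref{nh}) reduces to $dA=0$, \cite[Section 2.3]{DL}.
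\end{proof}

Put $\rho=r/\Gamma$. Near a point of $H$, take coordinates $(v,\rho,y)$ with $\xi=\partial_v$, and call $g^\varepsilon$ the pullback of $g$ by
\begin{equation}\label{scale}
(v,\rho,y)\mapsto(v/\varepsilon,\varepsilon\rho,y).
\end{equation}
The coefficients of $g$ are independent of $v$ up to flat terms, which are uniform in $v\in\mathbb R$ because the flow is isometric. By (\ref{first}), $g^\varepsilon$ converges smoothly on compact sets as $\varepsilon\to0$, uniformly in the chosen point. The limit is the Einstein \emph{near-horizon geometry} of $(\gamma,X)$, which by \cite[Section 2.3]{DL} is
\begin{equation}\label{nhg}
g^0=\Gamma(A\rho^2dv^2+2\,dv\,d\rho)+\gamma+2\rho K\,dv+|K|^2\rho^2dv^2.
\end{equation}
Therefore $g(\nabla\rho,\nabla\rho)=-A\rho^2/\Gamma+O(\rho^3)$, and (\ref{causal}) implies $A\ge0$.

\begin{definition}
The horizon is \emph{ultracold} if it is degenerate and $A=0$.
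\end{definition}

\section{Wave equations near the horizon}\label{s5}

In this section $H$ is not ultracold. If $\kappa\ne0$ we put $\rho=r$, and then $\kappa<0$ by (\ref{causal}) and (\ref{first}). In both cases the level sets $H_\rho$ are spacelike for small $\rho>0$. Estimates like the following one appear in \cite{P} for $\kappa\ne0$, and in \cite{Z} on the orbit space of a degenerate Killing horizon.

\begin{lemma}\label{wave}
If $F$ is a flat tensor, any equation $\Box u+\Rm*u=F$ has a unique flat solution on a small collar of $H$.
\end{lemma}

\begin{proof}
Let $\ell=|g(\nabla\rho,\nabla\rho)|^{-1/2}$, $e_0=\ell\nabla\rho$, and measure tensors with $g_+=g+2e_0^\flat\otimes e_0^\flat$. This metric is comparable, up to powers of $\rho$, with a smooth Riemannian metric on the closed collar. Put $w=1$ if $\kappa=0$ and $w=\rho^{-1/2}$ otherwise, so that $\ell w$ is comparable with $1/\rho$. We claim that
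\begin{equation}\label{bounds}
|\nabla e_0|\le Cw,\qquad|\Rm|\le Cw^2.
\end{equation}
If $\kappa=0$, this follows from $g^\varepsilon\to g^0$ near $\rho=1$, where $d\rho$ is timelike for $g^0$. If $\kappa\ne0$, complete $\partial_r$ and $L=\nabla r-\frac12g(\nabla r,\nabla r)\partial_r$ to a smooth null frame with vectors $e_i$. The frame $r^{-1/2}L$, $r^{1/2}\partial_r$, $e_i$ is uniformly equivalent to a $g_+$-orthonormal one. In it the curvature is $O(1/r)$, and $\nabla^2r$ is bounded because it vanishes on $TH\times TH$. This proves (\ref{bounds}).

Consider the tensor
\[
\mathcal T_{ab}=g_+(\nabla_au,\nabla_bu)-\tfrac12g_{ab}\big(g^{cd}g_+(\nabla_cu,\nabla_du)+w^2|u|^2\big).
\]
By (\ref{bounds}), the divergence of $\mathcal T(e_0,\cdot)$ is bounded by $Cw(|\nabla u|^2+w^2|u|^2)+C|F||\nabla u|$. So $\mathcal N(\rho)^2=\int_{H_\rho}(|\nabla u|^2+w^2|u|^2)$ satisfies
\begin{equation}\label{energy}
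\mathcal N'\le\frac C\rho\big(\mathcal N+\|F\|_{L^2(H_\rho)}\big).
\end{equation}
If $F=0$ and $u$ is flat, then $\rho^{-C}\mathcal N$ is non-increasing and tends to zero at $\rho=0$. Hence $u=0$.

For the existence, multiply $F$ by a cut-off function of $\rho/\delta$ which vanishes for $\rho\le\delta$ and equals one for $\rho\ge2\delta$. These sources are flat uniformly in $\delta$. Let $u_\delta$ be the solution which vanishes for $\rho\le\delta$. The tensor $\nabla^ju_\delta$ satisfies an equation of the same type, whose source involves only lower derivatives of $u_\delta$, with coefficients bounded by powers of $1/\rho$. By (\ref{energy}) and induction, its energy is $O(\rho^i)$ for every $i$, uniformly in $\delta$. By the Sobolev inequality, a subsequence converges to a flat solution.
\end{proof}

\begin{proposition}\label{warm}
If $H$ is not ultracold, then $\xi|_H$ extends to a Killing field on a collar of $H$.
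\end{proposition}

\begin{proof}
For any vector field $V$, the tensor $h=L_Vg$ satisfies (\ref{lin}) and $\dv h-\frac12d\tr h=(\Box V+\lambda V)^\flat$. Thus $\Box\xi+\lambda\xi$ is flat. By Lemma \ref{wave} there is $V$ with $V-\xi$ flat and $\Box V+\lambda V=0$. Now $h=L_Vg$ is flat and (\ref{lin}) becomes $\Box h+\Rm*h=0$, so $h=0$.
\end{proof}

\section{Ultracold horizons}\label{s6}

Now $\dim M=4$ and $H$ is ultracold. Passing to a double cover of the collar, we suppose it orientable. We will prove a unique continuation property for the part of the curvature which measures the failure of type D. A strategy of this kind was used in \cite{IK} for stationary black holes.

First we integrate (\ref{nh}), as in \cite{KuL}. The integral of (\ref{A}) shows that $K\not\equiv0$. The zeros of $K$ are isolated in the local spaces of generators, so $H^\circ=\{K\neq0\}$ is connected and dense. By Lemma \ref{bochner}, the contraction of $K$ with the area form of $\gamma$ is the differential of a basic function $x$. Locally on $H^\circ$ we have $\gamma=dx^2/B+B\,d\phi^2$ and $K=K_0\partial_\phi$, where $K_0$ is constant and $B,\Gamma$ depend on $x$. The trace-free part of (\ref{nh}) is $2\Gamma\Gamma''-\Gamma'^2=K_0^2$, so $\Gamma$ is a quadratic polynomial without real roots. After scaling $\Gamma$ and making affine changes of $x$ and $\phi$,
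\[
\Gamma=1+x^2,\qquad K=-2\partial_\phi .
\]
If we write $B=Q/\Gamma$, the equation $A=0$ becomes $xQ'-Q=-\lambda\Gamma^2$. Hence there is a constant $c$ such that
\begin{equation}\label{Q}
Q=\tfrac\lambda3(3+cx-6x^2-x^4),\qquad Q''=-4\lambda\Gamma.
\end{equation}

Next we introduce the models. Given $a,b\in\mathbb R$, put
\begin{gather*}
q=1+b\rho x,\qquad \zeta=1+a\rho-b\rho x+i(x-b\rho),\\
\Delta=-\tfrac\lambda3\rho^3\big(4a-bc+(a^2+4b^2)\rho\big),\\
Z=(1+b^2\rho^2)\partial_v+(2\rho+a\rho^2)\partial_\phi,\qquad Y=\Gamma\partial_\phi-(a-2bx)\partial_v,
\end{gather*}
and define $g_{a,b}$ by its inverse
\begin{equation}\label{model}
g_{a,b}^{-1}=\frac{q^2}{|\zeta|^2}\Big(\Delta\,\partial_\rho^2+2Z\partial_\rho+Q\,\partial_x^2+\frac{Y^2}Q\Big).
\end{equation}
Then $g_{0,0}$ is the metric (\ref{nhg}), and the scaling (\ref{scale}) takes $g_{a,b}$ to $g_{\varepsilon a,\varepsilon b}$. We use the null tetrad
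\begin{equation}\label{tetrad}
l=\frac q{|\zeta|}\Big(Z+\frac\Delta2\partial_\rho\Big),\qquad n=-\frac q{|\zeta|}\partial_\rho,\qquad m=\frac{q\,(Q\partial_x-iY)}{|\zeta|\sqrt{2Q}} .
\end{equation}

We apply the GHP formalism \cite{GHP} to minus the metric. In this section $\kappa,\sigma,\varrho,\tau$ denote spin coefficients and $\psi=\Psi_2$. The Teukolsky operator, \cite{T}, is
\[
T_2=(\tho-4\varrho-\bar\varrho)(\tho'-\varrho')-(\eth-4\tau-\bar\tau')(\eth'-\tau')-3\psi,
\]
and $T_{-2}$ is its primed version. For $s=\pm2$, the operator $T_s$ acts on $\Psi_{2-s}$.

\begin{lemma}\label{pd}
The metric $g_{a,b}$ satisfies $\Ric=\lambda g_{a,b}$. Its only non-zero Weyl scalar in the tetrad (\ref{tetrad}) is $\psi=\psi_0(q/\zeta)^3$, where $\psi_0=-\lambda(8+ic)/6$. Moreover $-2|\zeta|^2\zeta^2q^{-5}\,T_s\Psi=P_s(\zeta^2q^{-3}\Psi)$, where
\begin{align*}
P_s&=\Delta\partial_\rho^2+\big((1-s)\Delta'+2Z\big)\partial_\rho+(1-2s)Z'+c_s\Delta''+S_s,\\
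S_s&=\partial_xQ\partial_x+Q^{-1}\big(Y-\tfrac{is}2Q'\big)^2+2isY'+\tfrac32Q''.
\end{align*}
Here $c_s=(1-s)(1-2s)/6$, $Z'=dZ/d\rho$ and $Y'=dY/dx$.
\end{lemma}

\begin{proof}
By continuity we can suppose $b\neq0$. Write $a=b(t-1/t)$ and put
\[
\hat r=\sqrt{1+t^2}\,\frac{1-b\rho/t}{1+tb\rho},\qquad \hat p=\sqrt{1+t^2}\,\frac{x-t}{1+tx},\qquad\alpha=\frac t{1+t^2}.
\]
Then (\ref{model}) takes the Pleba\'nski--Demia\'nski form
\[
\frac{(1-\alpha\hat r\hat p)^2}{\hat r^2+\hat p^2}\Big(\hat\Delta\partial_{\hat r}^2+2(\hat r^2e_1+e_2)\partial_{\hat r}+\hat Q\partial_{\hat p}^2+\frac{(\hat p^2e_1-e_2)^2}{\hat Q}\Big),
\]
where $\hat\Delta,\hat Q$ are quartic polynomials, $e_1=(\partial_\phi-bt\partial_v)/\sqrt{1+t^2}$ and $e_2=-\sqrt{1+t^2}(\partial_\phi+\frac bt\partial_v)$. The relations between their coefficients which make this metric Einstein, \cite{PD}, amount to
\[
\Delta\,(\partial_\rho q)^2+Q\,(\partial_xq)^2=-\tfrac\lambda3|\zeta|^2\qquad\text{on }q=0,
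\]
and this is checked by substituting $x=-1/(b\rho)$. Also by \cite{PD}, the only Weyl scalar is a constant multiple of $(q/\zeta)^3$. The constant is fixed by the Gauss equation at $\rho=0$, which reads $-\frac12(Q/\Gamma)''=\frac\lambda3-2\operatorname{Re}\psi$.

In the coordinates $\hat r,\hat p$, the last assertion is the known separated form of the Teukolsky operator, \cite{DF,BS}, written in ingoing coordinates and in a tetrad regular at $\Delta=0$. This form is preserved by M\"obius changes of the two coordinates. Indeed, $Z$ and $Y$ transform as vector fields, $\Delta$ and $Q$ as their squares, and $\zeta^2q^{-3}\Psi$ as a density of weight $\frac12-s$ in $\rho$ and $\frac12$ in $x$, and $P_s$ is invariant for these weights.
\end{proof}

We return to $g$, with the orientation given by (\ref{tetrad}) for $g^0$. Since $g^\varepsilon\to g^0$, a scalar curvature invariant has the same value for $g$ and $g^0$ at a point of $H$. So, near $H$, the self-dual Weyl operator has a distinguished simple non-zero eigenvalue. Its eigenform determines two smooth null directions $l,n$ for which
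\[
\Psi_1=\Psi_3=0,\qquad\psi\ne0 .
\]
On $H$ we have $\Psi_0=\Psi_1=0$ in any tetrad whose first vector is $\xi$, because $R(\xi,U)V$ is proportional to $\xi$. A null rotation about $\xi$ then removes $\Psi_3$. So we can take $l$ tangent to the generators. The other direction is transverse to $H$, and it is $\xi$-invariant there by Proposition \ref{formal}. From now on we take $N$ in this direction, with the corresponding $\theta$ and collar.

We normalize the tetrad by $d\rho(n)=-\Gamma^{-1/2}$. The plane $\{l,n\}^\perp$ projects isomorphically onto $TH/\xi$. Using the orthogonal part of this isomorphism, we regard $\Psi_{2-s}$ as a $\rho$-dependent section of a fixed Hermitian line bundle over $H$. Put $E=(\Psi_0,\Psi_4)$. We write $O(E)$ for expressions which are linear in $E$, $\bar E$ and finitely many of their derivatives, with smooth coefficients.

The Bianchi identities are
\begin{equation}\label{bianchi}
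\begin{aligned}
3\kappa\psi&=(\eth'-\tau')\Psi_0,&\tho\psi&=3\varrho\psi+\sigma'\Psi_0,\\
3\sigma\psi&=(\tho'-\varrho')\Psi_0,\qquad&\eth\psi&=3\tau\psi+\kappa'\Psi_0,
\end{aligned}
\end{equation}
and their primed versions. Together with the Ricci identity $(\tho-\varrho-\bar\varrho)\sigma-(\eth-\tau-\bar\tau')\kappa=\Psi_0$, they give the exact equation
\begin{equation}\label{teuk}
T_s\Psi_{2-s}=3(\sigma\sigma'-\kappa\kappa')\Psi_{2-s},
\end{equation}
where $\kappa,\kappa',\sigma,\sigma'$ are $O(E)$.

The next lemma studies Taylor coefficients through the Teukolsky equation of the near-horizon geometry, as is done for linear perturbations in \cite{HKS}.

\begin{lemma}\label{Eflat}
$E$ is flat.
\end{lemma}

\begin{proof}
Suppose $\Psi_{2-s}=\rho^j(1+ix)^{-2}\chi+O(\rho^{j+1})$ with $j\ge0$. The section $\chi$ is $\xi$-invariant by Proposition \ref{formal}. Under (\ref{scale}), the tetrad $(l/\varepsilon,\varepsilon n,m)$ converges to the tetrad (\ref{tetrad}) of $g_{0,0}$, for which $\sigma=\kappa=0$. Dividing (\ref{teuk}) by the leading power of $\varepsilon$ and passing to the limit, we get $P_s(\rho^j\chi)=0$ with $a=b=0$, that is,
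\[
2(2j+1-2s)\,\partial_\phi\chi+S_s\chi=0.
\]
The operators $\partial_\phi$ and $S_s$ on invariant sections are smooth on all of $H$, since $K$ and the Teukolsky operator are. They commute, and for the volume of $\widetilde g$ the first is skew-symmetric and the second symmetric. So $\operatorname{Re}\langle S_s\chi,\partial_\phi\chi\rangle_{L^2}=0$. As $2j+1-2s$ is odd, $\partial_\phi\chi=0$. Then (\ref{Q}) gives
\[
0=-\langle S_s\chi,\chi\rangle_{L^2}=\int_HQ|\partial_x\chi|^2+\Big(\frac{Q'^2}Q+6\lambda\Gamma\Big)|\chi|^2 .
\]
There are no boundary terms at $Q=0$ because $\sqrt Q\,\partial_x\chi$ is bounded. Hence $\chi=0$.
\end{proof}

We denote by $\|\cdot\|_{j,\rho}$ the $C^j$ norm on $[0,\rho]\times H$.

\begin{lemma}\label{compare}
There are constants $a,b$ and a Killing field $\Phi$ of $\widetilde g$, commuting with $\xi$, with the following property. Redefine $\rho$ by $r=\Gamma\rho/q$. Then (\ref{model}), with $\partial_v=\xi$ and $\partial_\phi=\Phi$, defines a smooth metric $\bar g$ on a collar, and there is $d_0$ such that
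\begin{equation}\label{diff}
\|g-\bar g\|_{j,\rho}\le C_j\|E\|_{j+d_0,\rho}
\end{equation}
for all $j$ and all small $\rho$.
\end{lemma}

\begin{proof}
Let $u=(\psi/\psi_0)^{-1/3}$, with $u=1+ix$ on $H$. Let $\varpi$ be $u$ times the normalized self-dual eigenform, and put $\eta=\dv\varpi$. When $E=0$, the identities (\ref{bianchi}) say that $\varpi$ is a Killing spinor, so that $\nabla\varpi$ is linear in $\eta$, and $\eta$ is a complex Killing field, \cite[Chapter 6]{PRi}. These facts follow from (\ref{bianchi}) by differentiation and algebra, so in general they hold up to $O(E)$. The second derivative of a Killing field is its contraction with the curvature. Therefore $J=(u,\varpi,\eta,d\eta)$ satisfies a closed system
\begin{equation}\label{closed}
\nabla J=\mathcal P(J)+O(E),\qquad\Rm=\mathcal R(J)+O(E),
\end{equation}
where $\mathcal P,\mathcal R$ are smooth functions of the components of $J$ in an orthonormal frame. The models satisfy the same system without errors.

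Define real functions $a,b$ on $H$ by
\[
\Gamma N(u)=a-2bx-ib\Gamma .
\]
The right side is the value of $\partial_\rho(\zeta/q)$ at $\rho=0$. Fix $p\in H^\circ$ and compare $g$ at $p$ with $g_{a(p),b(p)}$ at a point with $\rho=0$ and $x=x(p)$, identifying the tetrads. The values of $u$, $\varpi$ and $du$ agree, and they determine $\eta$. By Lemma \ref{Eflat}, $\eta$ is Killing to infinite order, so $L_\eta\varpi=L_\eta\bar\varpi=0$ at $p$. This determines $d\eta$ up to a combination of $\varpi$ and $\bar\varpi$. The two remaining components are scalar curvature invariants, so for both metrics they equal those of $g_{0,0}$. Thus the values of $J$ agree.

By (\ref{closed}), all covariant derivatives of the curvature agree at $p$, so normal coordinates give a map which is an isometry to infinite order at $p$. It takes $H$ to $\{\rho=0\}$, both being totally geodesic. It takes $\xi$ to $\partial_v$ to infinite order, since both are Killing to infinite order and have the same value and the same $\omega$ at $p$. Hence it also matches $x$, $N$ and $N(u)$ to infinite order along $H$.

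In particular $da=db=0$ at $p$, so $a$ and $b$ are constant. Let $\partial_x$ and $Y$ be the lifts to $\ker\theta$ of $\partial_x$ and $-\Gamma K/2$, and put $\Phi=(Y+(a-2bx)\xi)/\Gamma$, which is smooth on $H$. By the same comparison, $\xi,\partial_x,\Phi$ commute on $H^\circ$. So $\Phi$ is Killing for $\widetilde g$, and $\bar g$ is locally $g_{a,b}$ over $H^\circ$. It is smooth everywhere, because $Q\partial_x^2+Y^2/Q$ is $\Gamma$ times the inverse of $\gamma|_{\ker\theta}$.

The $\bar g$-null field $q^2\partial_\rho$ is geodesic, since its dual form $\Gamma dv+(a-2bx)d\phi$ is independent of $\rho$. Thus, with $r=\Gamma\rho/q$, the field $\partial_r$ is geodesic for both metrics and equals $N$ on $H$. By the comparison above, $g$ and $\bar g$ have the same jets on $H$. Along the $r$-lines, write (\ref{closed}) and the Jacobi equation for the coordinate vector fields in a parallel frame. We obtain the same ordinary differential system for both metrics, with the same initial data, except for the terms $O(E)$. Gronwall's inequality, applied to the difference and its derivatives, gives (\ref{diff}).
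\end{proof}

From now on we normalize the tetrad of $g$ by $d\rho(n)=-q/|\zeta|$. If $(a,b)\ne(0,0)$, then $\Delta\not\equiv0$. Since $g-\bar g$ is flat, (\ref{causal}) forces $\Delta<0$ for small $\rho>0$.

\begin{lemma}\label{linear}
There are $\rho_0$, $C$ and $d$ such that every flat section $\chi$ satisfies
\[
\|\chi\|_{0,\rho}\le C(\rho_1-\rho)^{-6}\|P_s\chi\|_{d,\rho_1},\qquad0<\rho<\rho_1\le\rho_0 .
\]
\end{lemma}

\begin{proof}
The closure of the flows of $\xi$ and $\Phi$ is a torus of isometries which preserves $x$, so it has dimension two. It commutes with the symmetric elliptic operator $S_s+\xi^2$ on $H$. Take an orthonormal basis of joint eigensections, on which
\[
\xi=ik_1,\qquad\Phi=ik_2,\qquad S_s=-e.
\]
Put $\mu=|k_1|+|k_2|$. The pairs $(k_1,k_2)$ lie in a lattice. Integrating by parts as in Lemma \ref{Eflat}, we get $e\ge6\lambda-C\mu$.

We use the letters $\chi$ and $F$ also for the coefficients of $\chi$ and $P_s\chi$ along one eigensection. With $f=-\Delta$ and $k=(1+b^2\rho^2)k_1+(2\rho+a\rho^2)k_2$, they satisfy
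\begin{equation}\label{ode}
-f\chi''+\big(2ik-(1-s)f'\big)\chi'+\big((1-2s)ik'-c_sf''-e\big)\chi=F.
\end{equation}
It is enough to prove, with $C$ and $p$ independent of the eigensection, that
\begin{equation}\label{mode}
|\chi(\rho)|\le C(2+\mu)^p(\rho_1-\rho)^{-6}\|F\|_{C^p[0,\rho_1]}.
\end{equation}
Indeed, $\mu$, the maximum of an eigensection and the counting function grow polynomially with the eigenvalue of $S_s+\xi^2$. So (\ref{mode}) can be summed at the cost of finitely many derivatives. We take $\rho_0<1$ so small that, for some fixed $c_0>0$,
\begin{equation}\label{alt}
|k|\ge c_0\mu\ \text{ on }[0,\rho_0]\qquad\text{or}\qquad|k'|\ge c_0\mu\ \text{ on }[0,\rho_0].
\end{equation}

Suppose first that $(a,b)\ne(0,0)$. Shrinking $\rho_0$, we have $f\ge\rho^4/C$, $0<f'/f\le C/\rho$ and $|f''|/\sqrt f\le C/\rho$. Put
\[
\tilde e=\max(e,6\lambda),\qquad\Omega^2=k^2+f\tilde e,\qquad y=f\chi'-ik\chi.
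\]
Then $0\le\tilde e-e\le C\mu$, and (\ref{ode}) becomes
\begin{align*}
\chi'&=(ik\chi+y)/f,\\
y'&=(iky-\Omega^2\chi)/f+s\frac{f'}f(y+ik\chi)+(\tilde e-e-2sik'-c_sf'')\chi-F.
\end{align*}
The first terms of the two lines cancel in the derivative of $\mathcal N^2=|y|^2+\Omega^2|\chi|^2$. Since $|\Omega'|/\Omega\le|k'|/\Omega+f'/f$, we obtain
\[
\mathcal N'\le C\Big(\frac1\rho+\frac\mu\Omega\Big)\mathcal N+|F|.
\]
By (\ref{alt}), $|k(\rho)|\ge c_0\mu|\rho-\rho_*|$, where $\rho_*$ minimizes $|k|$ on $[0,\rho_0]$. Therefore
\[
\int_t^{\rho_0}\frac\mu\Omega\,d\rho\le\int_0^{\rho_0}\frac{\mu\,d\rho}{\sqrt{c_0^2\mu^2(\rho-\rho_*)^2+6\lambda f(t)}}\le C\log\frac{2+\mu}t .
\]
As $\mathcal N$ vanishes to infinite order at zero, Gronwall's inequality gives
\[
\mathcal N(\rho)\le\int_0^\rho\Big(\frac{2+\mu}t\Big)^{C}|F(t)|\,dt.
\]
Now $|\chi|\le C\rho^{-2}\mathcal N$, and Taylor's formula for the flat function $F$ yields (\ref{mode}).

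Suppose now that $a=b=0$, so that $f=0$ and $k$ is affine. If $\mu=0$, then $\chi=-F/e$ with $e\ge6\lambda$. Otherwise $\mu$ is bounded away from zero. Differentiate (\ref{ode}) three times and put $\alpha=\frac72-s\in\{\frac32,\frac{11}2\}$. Since $e$ is real,
\[
\big|\,(|k|^\alpha|\chi'''|)'\,\big|\le\tfrac12|k|^{\alpha-1}|F'''|.
\]
Let $\rho_*$ be the zero of $k$ in $[0,\rho_1]$, or $\rho_*=0$ if there is none. In both cases $|k|^\alpha\chi'''$ vanishes at $\rho_*$. On the segment $I$ between $\rho_*$ and $\rho$ we have $\max_I|k|\le|k(\rho)|/(\rho_1-\rho)$, and $|I|\le C\max_I|k|$ by (\ref{alt}). Integrating over $I$,
\[
|\chi'''(\rho)|\le C(\rho_1-\rho)^{-\alpha}\max_{[0,\rho_1]}|F'''|.
\]
Three integrations from zero give (\ref{mode}).
\end{proof}

\begin{theorem}\label{cold}
Let $H$ be an ultracold horizon and $\dim M=4$. Then $g=\bar g$ on a collar of $H$, and $(a,b)\ne(0,0)$. In particular, $g$ is of Petrov type D there, $\xi$ is a Killing field and the level sets $H_\rho$, $\rho>0$, are spacelike.
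\end{theorem}

\begin{proof}
The coefficients of $T_s$ depend smoothly on a finite jet of the metric. By (\ref{teuk}), (\ref{diff}) and Lemma \ref{pd}, the flat section $\chi=\zeta^2q^{-3}\Psi_{2-s}$ satisfies
\[
\|P_s\chi\|_{d,\rho_1}\le C\|E\|_{d_1,\rho_1}^2
\]
for some $d_1$. Extend $E$ by zero to $\rho<0$. Interpolation on $[-1,\rho_1]\times H$ gives $\|E\|_{d_1,\rho_1}\le C\|E\|_{0,\rho_1}^{3/4}\|E\|_{4d_1,\rho_1}^{1/4}$ with $C$ independent of $\rho_1$, and the last factor is bounded. By Lemma \ref{linear}, the function $z(\rho)=\|E\|_{0,\rho}$ satisfies
\[
z(\rho)\le C(\rho_1-\rho)^{-6}z(\rho_1)^{3/2},\qquad0<\rho<\rho_1\le\rho_0.
\]
So $z_j=z(\delta+2^{-j}\delta)$ satisfies $z_{j+1}\le C\delta^{-6}2^{6j}z_j^{3/2}$. Since $E$ is flat, we can choose $\delta$ with $C\delta^{-6}z_0^{1/2}\le2^{-12}$. By induction $z_j\le2^{-12j}z_0$, hence $z(\delta)=0$. Now (\ref{diff}) gives $g=\bar g$ for $\rho\le\delta$. If $a=b=0$, the level sets would be null, contradicting (\ref{causal}).
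\end{proof}

\section{Existence of the Killing field}\label{s7}

\begin{theorem}\label{main}
Let $(M,g)$ be a smooth spacetime with $\Ric=\lambda g$, $\lambda>0$, and let $H$ be a compact Cauchy horizon of the domain of dependence $D$. Suppose that $\dim M=4$, or that $H$ is not ultracold. Then there is a Killing field on $D$, smooth up to $H$, whose restriction to $H$ is nowhere zero and tangent to the generators.
\end{theorem}

\begin{proof}
Proposition \ref{warm} and Theorem \ref{cold} give such a field $V$ on a collar whose level sets $H_\rho$, $\rho>0$, are spacelike. If we passed to a double cover, the field $\xi$ descends to it. A level set can be made to descend too, replacing $\rho$ by its average under the deck transformation, which still has timelike gradient.

Along a past directed causal curve of $D$ starting at $H_\delta$, the function $\rho$ decreases strictly and the curve stays in the collar. Thus $H_\delta$ is a compact acausal spacelike hypersurface of the connected globally hyperbolic manifold $D$, and so it is a Cauchy hypersurface, \cite{BILY}. Extend $V$ to $D$ by solving $\Box V+\lambda V=0$. As in Proposition \ref{warm}, $L_Vg$ satisfies a homogeneous wave equation. It vanishes near $H_\delta$, hence on $D$.
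\end{proof}

\begin{corollary}
A four-dimensional globally hyperbolic spacetime with $\Ric=\lambda g$, $\lambda>0$, and no non-zero Killing field has no smooth Einstein extension in which it is bounded by a compact Cauchy horizon.
\end{corollary}

Both kinds of degenerate horizon occur.

\begin{example}\label{ex}
Take the Nariai metric $2\,dv\,d\rho+\lambda\rho^2dv^2+\lambda^{-1}g_{\mathbb S^2}$ with $v$ periodic. The domain of dependence of $\{\rho=\delta\}$, $\delta>0$, is $\{\rho>0\}$, and $\{\rho=0\}$ is a degenerate compact Cauchy horizon with $A>0$.

For $a=1$ and $b=c=0$, (\ref{model}) is the Kerr--de Sitter metric with three coincident horizons. Its quotient by a translation along $\partial_v$ is a smooth metric on $(-\epsilon,\epsilon)\times\mathbb S^1\times\mathbb S^2$, and $\{\rho=0\}$ is an ultracold compact Cauchy horizon.
\end{example}

\end{document}
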